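\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Fixed points and the diameter of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every connected Cayley graph of $\Sym(n)$ or $\Alt(n)$ is conjectured to have diameter polynomial in $n$. This has been shown when some non-trivial generator fixes $37\%$ of the points. We prove a polynomial bound as soon as some word of polynomial length fixes $n^{1/2+\eps}$ points and has order at least $n^\eps$. The exponent $1/2$ is critical, since every permutation of order at least $n^{1+\eps}$ has a short power of order at least $n^\eps$ that fixes $n^{1/2}$ points. Thus, in a counterexample to the conjecture, every short word of large order would have almost all points in cycles of length $n^{1/2+o(1)}$. We also prove that the diameter is polynomial whenever a ball of polynomial radius has $\exp(n^\eps)$ elements.
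\end{abstract}
\maketitle

\section{Introduction}
\subsection{Diameters of symmetric groups}
Let $A$ generate a finite group $G$, with $A=A^{-1}$ and $e\in A$. The diameter $\diam(G,A)$ of the Cayley graph is the least $\ell$ for which $A^\ell=G$. The following folklore statement is the alternating case of Babai's conjecture \cite{BS92}.

\begin{conj}\label{conj}
If $G=\Sym(n)$ or $\Alt(n)$, then $\diam(G,A)\le n^{O(1)}$ for every $A$.
\end{conj}

Helfgott and Seress \cite{HS} proved the bound $\exp(O((\log n)^4\log\log n))$. This is still the best general bound in print; see \cite{EMST}.

The known polynomial bounds mostly come from elements with many fixed points. Babai, Beals and Seress \cite{BBS} obtained one when a non-trivial generator fixes $0.67n$ points, and Bamberg et al.\ \cite{Bam} lowered this to $0.37n$. The results for random generators \cite{BH}, \cite{HSZ} produce such an element as a power of a word with a very long cycle. An arbitrary permutation offers much less: one can only be sure that $\sqrt n$ points lie in cycles of a common length.

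\subsection{Statement of results}
We show that anything beyond $\sqrt n$ by a power of $n$ is enough. Throughout, $G=\Sym(n)$ or $\Alt(n)$, and $A$ is as above.

\begin{main}
Let $\eps>0$. Suppose that some subset of $A^\ell$ generates a group with at least $n^{1/2+\eps}$ fixed points and at most $n^{1-\eps}$ orbits. Then
\[\diam(G,A)\le \ell\, n^{C},\]
where $C$ depends only on $\eps$.
\end{main}

For a single element, the condition on orbits can be replaced by one on the order.

\begin{cor}\label{cor:element}
If $A^\ell$ contains an element of order at least $n^\eps$ with at least $n^{1/2+\eps}$ fixed points, then $\diam(G,A)\le \ell\, n^{O_\eps(1)}$.
\end{cor}

\begin{cor}\label{cor:cycles}
For every $\eps>0$ there is $C$ with the following property. Suppose that $\diam(G,A)>\ell\, n^C$, and let $g\in A^\ell$ have order at least $n^{1+\eps}$. Then the cycles of $g$ of any one length cover fewer than $n^{1/2+\eps}$ points. In particular, all but $n^{1-\eps}$ points lie in cycles of length between $n^{1/2-2\eps}$ and $n^{1/2+\eps}$.
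\end{cor}

A random permutation has, with probability tending to $1$, order greater than $n^2$ and a cycle longer than $n^{3/4}$. So, for almost all $g$, \emph{every} generating set containing $g$ has diameter at most $n^C$, with $C$ absolute.

The proof of the Main Theorem passes through a second criterion.

\begin{thm}\label{thm:large}
If $|A^\ell|\ge\exp(n^\eps)$, then $\diam(G,A)\le \ell\, n^{O_\eps(1)}$.
\end{thm}

We do not prove Conj.~\ref{conj}. What remains is to exclude generating sets in which every short word either has order less than $n^{1+\eps}$ or has the cycle structure described in Cor.~\ref{cor:cycles}.

\subsection{Relation to previous work}
We finish by appealing to \cite{Bam}. As in \cite{BBS} and \cite{HS}, short random walks stand in for random permutations. The last step in the proof of Thm.~\ref{thm:large} is the ``creation'' argument of \cite[\S6]{HS}, itself indebted to Pyber \cite{Pyb}: a setwise stabilizer acts by conjugation on a few elements of a pointwise stabilizer. One round of that argument multiplies lengths by $n^{O(\log n)}$ in \cite{HS}, and by $n^{O(1)}$ in \cite{Hel}; here it multiplies them by a constant. Sharper bounds for far denser sets were obtained by Keevash and Lifshitz \cite{KL}.

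Several other ideas are borrowed. That symmetry forces a sharp threshold underlies \cite{BK} and its use for erasure codes in \cite{Kud}. Lemma~\ref{lem:rigid} combines Babai's splitting lemma \cite{Bab} with the growth of invariant sets familiar from work on Steiner designs \cite{BW}. In \S\ref{sec:words} we expose a random permutation in the manner of Broder and Shamir \cite{BrS}. The recursion in Lemma~\ref{lem:hanoi} is modelled on the Frame--Stewart solution of the Tower of Hanoi with several pegs.

\subsection{Outline}
A random walk mixes $r$-tuples in time $n^{O(r)}$. The heart of the proof is a loop that passes from $r$-tuples to $r^2$-tuples while multiplying lengths by only $r^{O(1)}$. The total cost of reaching $r=n^c$ is then polynomial.

Let $K$ be the given group and $F$ its set of fixed points. Let $h$ behave like a random permutation on $r$-tuples, let $z\in K$ have few fixed points, and put
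\[h_0=h,\qquad h_{i+1}=h_izh_i^{-1}.\]
The sets $F_i=\{a\in F:a^{h_i}\in F\}$ increase, by about $|F|^2/n$ points at each step. This is where the exponent $1/2$ enters. We can control about $\log r$ steps (\S\ref{sec:words}). The differences $F_{i+1}\setminus F_i$ serve as nested places in which some points are stored while others are moved. With $\log r$ such places, words of length $r^{O(1)}$ can move $r^3$ points at will (\S\ref{sec:main}).

This gives a large ball, but no useful probability distribution. In \S\S\ref{sec:restr}--\ref{sec:indep} we show that size alone yields a distribution that mixes $r^2$-tuples, which closes the loop. Once the ball has $\exp(n^c)$ elements, Thm.~\ref{thm:large} (\S\ref{sec:large}) takes over.

\section{Notation and preliminaries}
Permutations act on the right on $[n]=\{1,\dots,n\}$. We may assume that $\eps\le1/2$ and that $n$ is large in terms of $\eps$. Implied constants are absolute in \S\S\ref{sec:restr}--\ref{sec:indep} and may depend on $\eps$ afterwards. We write $\Omega_r$ for the set of $r$-tuples of distinct points, with the uniform probability measure, $(x)_k$ for the falling factorial, and $\Ent$ for Shannon entropy in natural units. Distributions are \emph{close} in the sense of total variation.

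A random permutation $u$ is \emph{$r$-uniform} if $\Prob(x^u=y)=(1\pm n^{-5r})/|\Omega_r|$ for all $x,y\in\Omega_r$. An event that can be decided by adaptively revealing $r$ values of $u^{\pm1}$ then has the same probability as for a uniform permutation, up to a factor $1\pm n^{-5r}$.

\begin{lem}\label{lem:walk}
Fix $r$, and let $K$ be generated by a subset of $A^\ell$. There is a random $k\in K\cap A^{\ell n^{O(r)}}$ such that $\Prob(x^k=y)=(1\pm n^{-5r})/|x^K|$ for all $x\in\Omega_r$ and $y\in x^K$. In particular, $A^{n^{O(r)}}$ supports an $r$-uniform permutation.
\end{lem}
\begin{proof}
At most $\log_2 n!$ of the generators are needed. Apply the standard bound on the mixing time of a lazy walk \cite[Lem.~4.1]{HS} to each orbit on $\Omega_r$.
\end{proof}

\begin{thm}[\cite{Bam}]\label{thm:bam}
If a generating set of $G$ contains a non-trivial element moving at most $0.63n$ points, then the diameter is at most $n^{O(1)}$.
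\end{thm}

Call a set of permutations \emph{separated} if any two distinct members agree at fewer than $0.4n$ points. By Thm.~\ref{thm:bam},
\begin{equation}\label{eq:sep}
A^t\text{ is separated, or }\diam(G,A)\le t\,n^{O(1)}.
\end{equation}

\section{Random restrictions}\label{sec:restr}
\subsection{Averaging}
\begin{lem}\label{lem:avg}
Let $u$ be $r$-uniform, $t<r$, $0<\gamma\le1/2$, $j\le n/2$ and $d\le(1-\gamma)(j-t)$. Let $\phi(T,x)\in[0,1]$ be defined for $j$-sets $T$ and $x\in\Omega_t$. For a $d$-set $S$ and a tuple $x$ avoiding $S$, put
\[\Phi(S,x)=\E\,\phi(T^u,x^u),\]
where $T$ is a uniform $j$-set containing $S$. Let $\bar\phi$ be the constant obtained when $u$ is replaced by a uniform permutation. Then, for all but a proportion $2n^t\delta^{-2}e^{-\gamma(r-t)}$ of the sets $S$, we have $|\Phi(S,x)-\bar\phi|\le\delta$ for every $x$.
\end{lem}
\begin{proof}
Fix $x$. It suffices to bound the mean square of $\Phi(S,x)-\bar\phi$, over $S$ avoiding $x$, by $2e^{-\gamma(r-t)}$. The law of $I=T\cap x$ does not depend on $S$, so by convexity we may fix $I$. Put $N=n-t$ and $j'=j-|I|$. For $j'$-subsets $T'$ of $[n]\setminus x$, let $\psi(T')$ be $\E\,\phi((T'\cup I)^u,x^u)$ minus the corresponding constant for a uniform permutation. Then $|\psi|\le1$.

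For an $i$-set $R$, let $D_i\psi(R)$ be the mean of $\psi$ over $T'\supseteq R$. We must bound $\|D_d\psi\|_2^2$. If $i\le r-t$, then $D_i\psi(R)$ compares two expectations of a $[0,1]$-valued function of $(R^u,x^u)$, so $|D_i\psi|\le n^{-5r}$. We may therefore assume that $d>r-t$.

Write $\psi=\sum_k\psi_k$, where $\psi_k$ lies in the irreducible constituent spanned by the products $\prod_{l=1}^k(1_{a_l\in T'}-1_{b_l\in T'})$ with all $a_l,b_l$ distinct. Evaluating $D_i^*D_i$ on such a product gives
\[\|D_i\psi\|_2^2=\sum_k\lambda_k(i)\|\psi_k\|_2^2,\qquad
\lambda_k(i)=\frac{(i)_k\,(N-j')_k}{(j')_k\,(N-i)_k}.\]
For $k\le r-t$ we have $\lambda_k(d)\le n^{2r}\lambda_k(r-t)$, so these terms contribute at most $n^{-8r}$. For larger $k$ we have $\lambda_k(d)\le(d/j')^k\le e^{-\gamma(r-t)}$.
\end{proof}

\subsection{Following a point}
A \emph{scheme} of size $j$ attaches to each $j$-set $T$ a random permutation $X_T$ and a random variable $I_T$ that determines $X_T|_T$. For a point $a$, let $e^{-\xi}$ be the conditional probability, given $I_T$, of the value taken by $a^{X_T}$. Fix $d<j$. Take $S\subset T$ uniformly with $|S|=d$ and $|T|=j$, take $a$ uniformly outside $S$, and put
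\[\lambda=\E\, e^{-\xi},\qquad \zeta=\E\min(\xi/\log n,\,1).\]

We define a walk. Start with a uniform $d$-set $S_0$ and a uniform point $a_0\notin S_0$. At step $i$, choose a uniform $j$-set $T_i\supset S_{i-1}$, a fresh copy $u_i$ of $u$, and a fresh copy $(X_i,I_i)$ of the pair attached to $T_i^{u_i}$. Apply $u_iX_i$ to $(S_{i-1},a_{i-1})$ to obtain $(S_i,a_i)$. In the \emph{conjugating} walk, apply $u_iX_iu_i^{-1}$ instead.

After $s$ steps, let $\mathcal I$ consist of $S_0$, $a_0$ and all the $(T_i,u_i,I_i)$. It determines the final image of each point of $S_0$, and the $X_i$ are independent given $\mathcal I$. Let $p$ be the conditional probability, given $\mathcal I$, of the value taken by $a_s$.

\begin{lem}\label{lem:follow}
Let $0<\gamma\le 1/2$, $j\le n/2$ and $d\le(1-\gamma)(j-2)$. Let $u$ be $r$-uniform with $\gamma r\ge100\log n$. For either walk:
\begin{enumerate}
\item[(a)] if $s\le n$, then $\E\, p\le 1/(n-d)+\lambda^s+O(n^{-20})$;
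\item[(b)] if $0<\eta<1$ and $n$ is large in terms of $s$ and $\eta$, then
\[\Ent(a_s\mid\mathcal I)\ge(1-\eta)\bigl(1-(1-\zeta)^s\bigr)\log n-n^{-\eta/3}.\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $X_i'$ be a conditionally independent copy of $X_i$, given $(T_i,u_i,I_i)$. Use these copies to move a second point $a_i'$, starting from $a_0'=a_0$. Then $p$ is the probability that $a_s'=a_s$, given $\mathcal I$ and all the $X_i$. Write $\xi_i$ for the value of $\xi$ at step $i$, and $\zeta_i=\min(\xi_i/\log n,1)$.

Each $S_{i-1}$ is uniformly distributed. Apply Lemma~\ref{lem:avg} with $t\le2$ and $\delta=n^{-30}$. Outside an event of probability $O(\delta)$, the following hold given the past, each with error at most $\delta$:
\begin{itemize}
\item $\zeta_i$ has mean $\zeta$;
\item if $a_{i-1}=a'_{i-1}$, then $a_i=a'_i$ with probability $\lambda$;
\item if $a_{i-1}\ne a'_{i-1}$, then $a_i=a'_i$ with probability $\mu$, a constant.
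\end{itemize}
For $a\notin S$, exactly one $b\notin S$ has $b^{X_T'}=a^{X_T}$. Hence $\lambda+(n-d-1)\mu=1$. Also $\lambda\ge1/(n-d)\ge\mu$. The two-state chain with these parameters has second eigenvalue $\lambda-\mu$, and its stationary measure gives mass $1/(n-d)$ to equality. This proves (a).

For (b), note that $p\le\exp(-\sum\xi_i)+p'$, where $p'$ is the conditional probability that the two points separate and meet again. We have $\E\, p'\ll s/n$. So $p'\le n^{-1+\eta/2}$ outside an event of probability $O(sn^{-\eta/2})$, and then
\[-\log p\ge\min\Bigl(\sum\xi_i,\ (1-\eta)\log n\Bigr)-n^{-\eta/2}.\]
The minimum is at least $(1-\eta)(1-\prod(1-\zeta_i))\log n$, and the product has mean $(1-\zeta)^s+O(s\delta)$. Since $\Ent(a_s\mid\mathcal I)=\E(-\log p)$, we are done.
\end{proof}

\section{Large sets and independence}\label{sec:indep}
In this section $B=B^{-1}$ is a set of permutations containing $e$, $X$ is uniform on $B$, $u$ is an independent random element of $B$, and $2\le r\le n^{1/10}$. Consider the walk on $\Omega_r$ that stays put with probability $1/2$, and otherwise applies $uX$ or its inverse with equal probability. Let $\theta\ge0$ be its spectral gap. If $\theta>0$, then $O(\theta^{-1}r\log n)$ steps give an $r$-uniform permutation. We bound $\theta$ in two ways, both starting from the next lemma.

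\begin{lem}\label{lem:slow}
There is a function $f\ge0$ of mean $1$ on $\Omega_r$ whose conditional expectations $f_i=\E(f\mid x_1,\dots,x_i)$ satisfy
\[f_i\le nf_{i-1},\qquad \E\,|f_i(x^{uX})-f_i(x)|\ll\sqrt\theta,\qquad \E(f_\tau1_{\tau\le r})\ge1/4,\]
where $\tau$ is the first $i$ with $f_i\ge3/2$.
\end{lem}
\begin{proof}
Take an eigenfunction $v$ of mean zero and eigenvalue $1-\theta$, positive on at most half of $\Omega_r$. The Dirichlet form of $v_+$ is at most $\theta\|v_+\|_2^2$. Put $f=v_+^2/\|v_+\|_2^2$. The first bound is clear. The second holds for $f$ by Cauchy--Schwarz, and so for each $f_i$. Finally,
$\E(f_\tau1_{\tau\le r})=\E(f1_{\tau\le r})\ge\E(f1_{f\ge3/2})\ge1-3/4$.
\end{proof}

\subsection{Independence at small cost}
\begin{prop}\label{prop:cheap}
Let $B$ be separated, with $|B|\ge n^{3r}$. If $B$ supports a $\lceil200\log n\rceil$-uniform permutation $u$, then $B^{O((r\log n)^3)}$ supports an $r$-uniform one.
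\end{prop}
\begin{proof}
Use the scheme $X_T=X$, $I_T=X|_T$ of size $j=2r$, with $\gamma=1/2$ and any $d<r$. Two conditionally independent copies of $X$ coincide with probability at most $n^j/|B|\le1/2$. By separation, $\lambda\le0.7$.

Let $s=\lceil60\log n\rceil$ and $W=u_1X_1\cdots u_sX_s$. By Lemma~\ref{lem:follow}(a) and Cauchy--Schwarz, the law of $a_s$ given $\mathcal I$ is on average $O(n^{-9})$-close to uniform on $[n]\setminus S_s$. Sum over $d<r$. For uniform $x\in\Omega_r$, it follows that $(x,x^W)$ is $O(n^{-8})$-close to a pair of independent uniform tuples.

Put $\phi_i=\min((f_i-5/4)_+,2n)$. Since $3/2\le f_\tau\le3n/2$, we have $\phi_\tau\ge f_\tau/6$. So $\E\phi_i\ge1/(24r)$ for some $i$. As $\phi_i$ vanishes on at least a fifth of $\Omega_r$, we get $\|\phi_i-\E\phi_i\|_1\gg1/r$. On the other hand, the function $x\mapsto\E_W\phi_i(x^W)$ lies within $O(n^{-7})$ of $\E\phi_i$ and within $O(s\sqrt\theta)$ of $\phi_i$, in $L^1$. Hence $\theta\gg(r\log n)^{-2}$.
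\end{proof}

\subsection{Independence at polynomial cost}
Prop.~\ref{prop:cheap} needs more independence than Lemma~\ref{lem:walk} provides. We obtain it from a rigidity statement.

\begin{lem}\label{lem:rigid}
Let $0<\beta\le1$, and let $t\ge C\beta^{-2}\log n$ for a large absolute $C$. Let $\Gamma_1,\dots,\Gamma_t$ be loopless digraphs on $[n]$. Suppose that in each of them all in-degrees are at most $n/2$, and at least $\beta n$ vertices have an out-neighbour. Let $u_1,\dots,u_t$ be independent and $6$-uniform. With probability at least $1/2$, there is a point $a$ such that only the identity fixes $a$ and preserves every $\Gamma_k^{u_k}$.
\end{lem}
\begin{proof}
Let $\Delta$ be the largest in-degree that occurs, say in $\Gamma_1$. Reveal $u_1$, and let $a$ have in-degree $\Delta$ in $\Gamma_1^{u_1}$. We reveal the other graphs in turn. Call a set \emph{invariant} if it is preserved by all permutations that fix $a$ and preserve the graphs revealed so far. The in-neighbourhood of $a$ is invariant.

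Suppose that $S$ is invariant and $\Delta\le|S|\le n/2$. Let $\Gamma^u$ be the next graph, let $\Gamma(b)$ denote an out-neighbourhood, and put $\nu(b)=|\Gamma(b)^u\cap S|$. The images under $u$ of the level sets of $\nu$ become invariant. We claim that, conditionally on any values of $b^u,b'^u$ outside $S$,
\begin{equation}\label{eq:anti}
\Prob(\nu(b)\ne\nu(b'))\gg\min(1,\omega),\qquad
\omega=\frac{|S|}{n}\,\bigl|(\Gamma(b)\triangle\Gamma(b'))\setminus\{b,b'\}\bigr|.
\end{equation}
Indeed, up to negligible errors, the first four moments of $Y=\nu(b)-\nu(b')$ are those of a sum of $|S|$ samples, without replacement, from $n-2$ numbers in $\{0,\pm1\}$. So $\E Y^2\gg(\E Y)^2+\omega$. Comparison with sampling with replacement \cite[Thm.~4]{Hoe} gives $\E Y^4\ll(\E Y)^4+\omega^2+\omega$. Now \eqref{eq:anti} follows from $\Prob(Y\ne0)\ge(\E Y^2)^2/\E Y^4$.

By the bound on in-degrees, for each $b$ at least a quarter of all $b'$ have $\omega\ge|\Gamma(b)||S|/(4n)$. Put
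\[\mu=\sum_b\min(1,|\Gamma(b)||S|/n)\ge\beta|S|,\]
and let $Q$ count the pairs with $b^u,b'^u\notin S$ and $\nu(b)\ne\nu(b')$. Then $\E Q\gg n\mu$. Also $Q\le2n\,|\{b:\nu(b)>0\}|$. At most $\mu$ vertices have $|\Gamma(b)|\ge n/|S|$, and the sum of $\nu(b)$ over the others has second moment $O(\mu^2+\Delta\mu)$. Thus $\E Q^2\ll n^2\mu^2/\beta$. By the Paley--Zygmund inequality, $Q\gg n\beta|S|$ with probability $\gg\beta$. In that event the level sets yield an invariant set $S'$, disjoint from $S$, with $\beta|S|\ll|S'|\le(n-|S|)/2$.

Replace $S$ by $S\cup S'$ and repeat while $|S|<n/4$. With probability at least $0.9$, after $O(\beta^{-2}\log n)$ graphs we reach $n/4\le|S|\le3n/4$. Passing to the complement if need be, assume $|S|\le n/2$. By \eqref{eq:anti}, each further graph now distinguishes any two given points outside $S$ with probability $\gg\beta$. So, with probability at least $0.9$, another $O(\beta^{-1}\log n)$ graphs make every point outside $S$ invariant. Repeat this last stage with $\lceil n/4\rceil$ of those points in place of $S$.
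\end{proof}

\begin{prop}\label{prop:seed}
If $B$ supports a $6$-uniform permutation $u$, and $\log|B|\ge Cr^5(\log n)^2$ for a large absolute $C$, then $B^{n^{22}}$ supports an $r$-uniform permutation.
\end{prop}
\begin{proof}
Suppose, for a contradiction, that $\theta\le n^{-20}$. In Lemma~\ref{lem:slow} we have $\E|f_{\min(\tau,r)}-1|\ge1/12$. Let $\chi$ equal $1$ on $[0,3/2]$, vanish on $[2,\infty)$, and be linear in between. For some $j$, the function
\[v=\chi(f_{j-1})(f_j-f_{j-1})\]
then has $\E|v|\gg1/r$. It has mean zero, and
\[|v|\le2n,\qquad\E(|v|\mid x_1,\dots,x_{j-1})\le4,\qquad \E|v(x^{uX})-v(x)|\ll n\sqrt\theta.\]
Let $v_i=\E(v\mid x_1,\dots,x_i,x_j)$ for $0\le i<j$. These functions inherit the last bound. Since $uX$ is $6$-uniform and $v_0$ depends on one point only, $\E|v_0|\ll n^{-9}$. Hence $\E|v_i-v_{i-1}|\gg r^{-2}$ for some $i\ge1$. Write $v_i=v_i(y,b,c)$, where $y=(x_1,\dots,x_{i-1})$, $b=x_i$ and $c=x_j$.

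Round $v_i$ to $M=\lfloor nv_i+\alpha\rfloor$. By averaging, we can choose $\alpha\in[0,1]$ so that $M(x^{uX})\ne M(x)$ with probability $O(n^2\sqrt\theta)$. Let $m(y,c)$ be the lower median of $M(y,b,c)$ as $b$ varies. Let $\Gamma^+(y)$ have an arc $b\to c$ when $M(y,b,c)>m(y,c)$, and define $\Gamma^-(y)$ by the opposite inequality. All in-degrees are at most $n/2$.

Consider the mean of $|v_i-m/n|$ over $c$. It is $O(1)$ for every $(y,b)$. It is at most $1/n$ if $b$ has no out-neighbour in either graph. Its average over $(y,b)$ is at least $\frac12\E|v_i-v_{i-1}|$. So there are $\beta\gg r^{-2}$ and a choice $\Gamma=\Gamma^\pm$ such that, for a proportion at least $\beta$ of the tuples $y$, at least $\beta n$ vertices of $\Gamma(y)$ have an out-neighbour. For $y$ uniform among these tuples,
\[\Prob\bigl(\Gamma(y)^{uX}\ne\Gamma(y^{uX})\bigr)\ll\beta^{-1}n^4\sqrt\theta\le n^{-5}.\]

Take $t=O(r^4\log n)$ independent copies $(y_k,u_k)$ of $(y,u)$. With positive probability, the conclusion of Lemma~\ref{lem:rigid} holds for the graphs $\Gamma(y_k)^{u_k}$, and at least half of all $g\in B$ satisfy $\Gamma(y_k)^{u_kg}=\Gamma(y_k^{u_kg})$ for every $k$. Since $|B|>2n^{tr+1}$, two distinct such elements $g,g'$ agree at $a$ and on every $y_k^{u_k}$. Then $g'g^{-1}$ fixes $a$ and preserves all the graphs, a contradiction.
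\end{proof}

\section{Growth of large sets}\label{sec:large}
We now prove Thm.~\ref{thm:large}. Put $r=\lfloor n^{\eps/6}\rfloor$, $\gamma=r^{-1/4}$ and $r'=\lfloor r^{1/4}\rfloor$. By Lemma~\ref{lem:walk} and Prop.~\ref{prop:seed}, some ball $A^{\ell'}$ with $\ell\le\ell'\le\ell n^{O(1)}$ supports an $r$-uniform $u$.

Let $\eta>0$ be small in terms of $\eps$. Choose $s$ so that
\[1-(1-x/3)^s\ge(1-\eta)\min(3x,1)\qquad(0\le x\le1),\]
and put $P=10s+6$. Since $\log|G|\le n\log n$, one of the balls $B=A^{\ell'P^i}$ with $i\ll\eta^{-1}\log n$ satisfies
\begin{equation}\label{eq:nogrowth}
\log|B^P|\le(1+\eta)H,\qquad\text{where }H=\log|B|\ge n^\eps.
\end{equation}
Its radius is $\ell n^{O(1)}$. By \eqref{eq:sep}, it is enough to derive a contradiction from the assumption that $B^P$ is separated.

\subsection{The entropy profile}
For a random permutation $Y$ and an independent uniform tuple $x\in\Omega_{j+1}$, let
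\[\Ent_j(Y)=\Ent(x_{j+1}^Y\mid x,x_1^Y,\dots,x_j^Y).\]
These numbers are non-increasing in $j$, and their sum is $\Ent(Y)$. Let $X$ be uniform on $B$, and put $\alpha_j=\Ent_j(X)$. By separation, $\alpha_j=0$ for $j\ge0.4n$. Let $k$ be the first $j$ with $\alpha_j<\frac13\log n$, and let $k_1$ be the first with $\alpha_j<n^{-\eta/4}$.

If the images of $j$ points do not determine $X$, then two conditionally independent copies of $X$ differ at a further random point with probability at least $0.3$. So this happens with probability $O(\alpha_j)$. Hence $\sum_{j\ge k_1}\alpha_j\ll\alpha_{k_1}H=o(H)$. With $H'=\sum_{k\le j<k_1}\alpha_j$, we obtain
\begin{equation}\label{eq:lower}
k\log n+H'\ge(1-o(1))H.
\end{equation}

Let $W=u_1X_1\cdots u_sX_s\in B^{2s}$ and $j(d)=\lceil(1+2\gamma)d\rceil+2$. When $j(d)<k_1$, use the scheme $X_T=X$, $I_T=X|_T$ of size $j(d)$. It has $\E\xi\ge0.9\alpha_{j(d)}$ and $\E(\xi-2\log n)_+\le1/n$, so $\zeta\ge\alpha_{j(d)}/(3\log n)$. Lemma~\ref{lem:follow}(b) gives
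\begin{equation}\label{eq:profile}
\Ent_d(W)\ge(1-2\eta-o(1))\min(3\alpha_{j(d)},\log n).
\end{equation}
Sum over $d$, using monotonicity and $\Ent(W)\le(1+\eta)H$. This yields $k\log n+3H'\le(1+5\eta)H$. Together with \eqref{eq:lower}, it shows that $H'\le3\eta H$ and $k\log n\ge(1-4\eta)H$.

From now on let $d=\lfloor(1-4\gamma)k\rfloor$, so that $d\log n\ge(1-5\eta)H$. By \eqref{eq:profile}, the mean of $\Ent(W|_S)$ over $d$-sets $S$ is at least $(1-3\eta)d\log n$. So, for at least half of all $S$, the elements of $B^{2s}$ have at least $n^{(1-6\eta)d}$ distinct restrictions to $S$. For each such $S$, \eqref{eq:nogrowth} and the pigeonhole principle give
\begin{align}
|\{g\in B^{8s+6}:g\text{ fixes }S\text{ pointwise}\}|&\le|B^P|\,n^{-(1-6\eta)d}\le e^{12\eta H},\label{eq:point}\\
|\{g\in B^{4s}:S^g=S\}|&\ge d!\,n^{-6\eta d}\ge e^{\eps H/2}.\label{eq:set}
\end{align}

\subsection{Few generators with large orbits}
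\begin{lem}\label{lem:orbits}
There is $t$, depending on $\eps$ but not on $\eta$, with the following property. For at least $3/4$ of all $d$-sets $S$, some $t$ elements of $B^6$ fix $S$ pointwise and generate a group that has at least $0.4n$ points in orbits of size at least $n^{1-\eps/2}$.
\end{lem}
\begin{proof}
We first find orbits of size $r'$. Since $\alpha_{k-1}\ge\frac13\log n$, at least a third of all $(k-1)$-sets $T$ are fixed pointwise by some $Z_T\in B^2\setminus\{e\}$. Such an element moves more than $0.6n$ points. Put $Z_T=e$ for the other sets. Given a set $S'$ of size $j=\lfloor(1-2\gamma)k\rfloor$, let $Z=uZ_{T^u}u^{-1}\in B^4$, with $T\supset S'$ uniform. Then $Z$ fixes $S'$ pointwise.

A permutation has at most $(2en/m)^{m/2}$ invariant $m$-sets without fixed points. Hence Lemma~\ref{lem:avg}, with $\delta=n^{-r'}$, shows the following for all but a proportion $o(1)$ of the sets $S'$:
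\begin{itemize}
\item $Z$ moves each point outside $S'$ with probability at least $1/6$;
\item for $m\le r'$, each $m$-set is $Z$-invariant and free of fixed points with probability at most $(Cr'/n)^{m/2}$, where $C$ is absolute.
\end{itemize}
Take $56$ independent copies of $Z$. Give each point a weight equal to the number of copies that move it. The expected number of common invariant sets of size $m\le r'$ and weight at least $4m$ is at most
\[\sum_{m\ge1}n^m2^{56m}(Cr'/n)^{2m}=o(1).\]
So there is an outcome with no such set and with total weight at least $8(n-j)$. Orbits of size at most $r'$ then carry weight at most $4(n-j)$. Thus the $56$ elements generate a group $K_{S'}$ with at least $(n-j)/14$ points in orbits larger than $r'$. Let $K_{S'}$ be trivial for the exceptional $S'$.

Now use the conjugating walk for the scheme of size $j$ in which $X_{S'}$ is uniform on $K_{S'}$ and $I_{S'}$ is constant. Here $\zeta\ge\eps/1000$. By Lemma~\ref{lem:follow}(b), there is $s'$, depending only on $\eps$, such that $\Ent(a_{s'}\mid\mathcal I)\ge(1-\eps/100)\log n$. The data $\mathcal I$ specify $t=56s'$ elements of $B^6$ that fix $S_0$ pointwise, and $a_{s'}$ lies in the orbit of $a_0$ under the group they generate. So the logarithm of the size of this orbit has mean at least $(1-\eps/100)\log n$. These elements are chosen without reference to $a_0$. By Markov's inequality, for at least $3/4$ of all $S_0$ there is an outcome in which at least $92\%$ of the points outside $S_0$ have orbits of size at least $n^{1-\eps/2}$.
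\end{proof}

\subsection{Conjugation}
Choose $S$ satisfying \eqref{eq:point}, \eqref{eq:set} and Lemma~\ref{lem:orbits}, with elements $y_1,\dots,y_t$. Pick one point in each of the at most $n^{\eps/2}$ large orbits. A permutation $g$ is determined on these orbits by the images of the chosen points and by the conjugates $g^{-1}y_ig$. By separation, these data determine $g$ within $B^{4s}$. If $S^g=S$, then the conjugates are counted in \eqref{eq:point}. Therefore
\[e^{\eps H/2}\le e^{12t\eta H}\,n^{n^{\eps/2}}.\]
This is false for $\eta\le\eps/(100t)$, and Thm.~\ref{thm:large} follows. \qed

\section{Words in a random permutation}\label{sec:words}
Let $K$ be the group in the Main Theorem and $F$ its set of fixed points. From here on,
\[R=n^{\eps/2},\qquad\eta=n^{-\eps/10},\qquad q=\lceil4/\eps\rceil.\]
Call a point \emph{mobile} if its $K$-orbit has size at least $R$. All but $n/R$ points are mobile. The mean number of fixed points of an element of $K$ is the number of orbits. So Lemma~\ref{lem:walk} provides $z\in K\cap A^{\ell n^{O(1)}}$ with at most $2n^{1-\eps}$ fixed points.

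\subsection{Trajectories}
We consider words of the form
\[hz^{\pm1}h^{-1}z^{\pm1}h\cdots hz^{\pm1}h^{-1}\]
with at most $m$ letters $h^{\pm1}$. Here $m\le n^c$, and $c>0$ is small in terms of $\eps$. Write $a\xrightarrow{w}b$ if $a^w=b$ and each letter $z^{\pm1}$ moves the point to which it is applied along the way. Such a trajectory is \emph{regular}.

\begin{lem}\label{lem:word}
Fix $k$. Let $w_1,\dots,w_k$ be words of this form, and let $a_1,b_1,\dots,a_k,b_k$ be distinct points. For $h$ uniform in $\Sym(n)$, let $p$ be the probability that $a_i\xrightarrow{w_i}b_i$ for all $i$. Then:
\begin{enumerate}
\item[(a)] $p\ge(1-O_k(m/R))\,n^{-k}$;
\item[(b)] $p\ll_km^{2k}n^{-k}$;
\item[(c)] $p\le(1+O_k(m^{2k+2}/n))\,n^{-k}$, provided that neither $z$ nor $z^{-1}$ takes any $a_i$ to one of the other $2k-1$ points.
\end{enumerate}
\end{lem}
\begin{proof}
View $h$ as a random matching between two copies of $[n]$. The \emph{endpoints} $a_i,b_i$ lie in the first copy, and $z$ acts within each copy. Follow the trajectories one after another, revealing edges of the matching as they are needed. Call the random end of a newly revealed edge an \emph{answer}. Stop if a trajectory is irregular or ends at the wrong point.

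For (a), require each answer, other than the last of its trajectory, to be moved by $z$. Require also that neither it nor its images under $z^{\pm1}$ be endpoints or previously visited vertices. Each requirement fails with probability $O_k(1/R)$. The last step of each trajectory then reveals a new edge, whose answer is $b_i$ with probability at least $1/n$.

For the upper bounds, join the visited vertices and the endpoints by the $z$-steps used so far. Call the resulting components \emph{clusters}, except that all components containing endpoints form a single \emph{root} cluster. The revealed edges make the set of clusters into a connected multigraph. Its cycle rank $\rho$ is the number of answers whose cluster contains an endpoint or an earlier answer. It rises by at most one at each step.

By regularity, every cluster has degree at least $2$, except perhaps the root and the cluster now occupied. Since $\sum(\deg-2)=2\rho-2$, all degrees are at most $2\rho+2$. Every vertex other than the endpoints and the current position is matched. So clusters have $O_k(1)$ vertices while $\rho\le k+1$. If $\rho$ reaches a value $l\le k+1$, then $l$ answers have the form $v^{z^i}$, with $i=O_k(1)$ and $v$ an endpoint or an earlier answer. This has probability $O_k((m^2/n)^l)$.

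If all the trajectories succeed, then the root ends with degree at least $2k$ and every other cluster with degree at least $2$. Thus $\rho\ge k$, which proves (b).

For (c), we may discard the event $\rho>k$. If $\rho=k$, then the root consists of the endpoints alone, and all other clusters have degree $2$. So the endpoints are paired off by $k$ disjoint paths. By hypothesis no $z$-step meets any $a_i$. A trajectory arriving at some $a_i$ could therefore neither stop nor continue. It follows that each path joins some $a_i$ to some $b_j$, and then that each trajectory traverses exactly one path. Hence the last step of the $i$th trajectory reveals a new edge with answer $b_i$. This happens for all $i$ with probability at most $(n-km)^{-k}$.
\end{proof}

\subsection{Nested sets of fixed points}
\begin{prop}\label{prop:nest}
There are $c,C>0$, depending only on $\eps$, with the following property. Suppose that $L\ge1$, $4^{L+1}\le n^c$, $T\ge\ell n^C$, and that $A^T$ supports a $C4^L$-uniform permutation $h$. Then there are sets $U,D_1,\dots,D_L\subseteq[n]$, elements $g_1,\dots,g_L\in A^{C4^LT}$ and a random $\sigma\in A^{C4^LT}$ such that:
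\begin{enumerate}
\item[(i)] $|U|\ge(1-\eta)n$, and $|D_i|\ge n^\eps$ for all $i$;
\item[(ii)] $g_i$ fixes $D_1,\dots,D_{i-1}$ pointwise and maps $D_i$ into $U$;
\item[(iii)] $\sigma$ fixes every $D_i$ pointwise;
\item[(iv)] for all distinct $a,b\in U$, the law of $(a,b)^\sigma$ is $O(\eta)$-close to uniform.
\end{enumerate}
\end{prop}
\begin{proof}
Let $h_0=h$, $h_{i+1}=h_izh_i^{-1}$ and $F_i=\{a\in F:a^{h_i}\in F\}$. Then $h_{i+1}$ fixes $F_i$ pointwise, so $F_i\subseteq F_{i+1}$. Put $w=h_{2L+2}$ and $m=4^{L+1}$, and let
\[Z=k_0wk_1w\cdots wk_q,\]
where the $k_i$ are independent and uniform in $K$. Every moment computed below is an average of probabilities of events that involve $O(m)$ values of $h$. So we may compute as though $h$ were uniform. We show that each required property holds for $h$ with probability $1-o(1)$.

\smallskip\emph{Step 1: the set $U$.}
Say that a mobile point \emph{survives} $Z$ if each of its $q$ passages through $w$ is regular and ends at a mobile point other than its starting point. Given $h$, let $U$ be the set of mobile points that survive with probability at least $1-\eta$. Note that $U\cap F=\emptyset$.

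Condition on any $m$ or fewer values of $h$, and follow a mobile point $a$ through $Z$. Each passage begins at a uniform point of an orbit of size at least $R$, which is unmatched with probability $1-O(m/R)$. Arguing as for Lemma~\ref{lem:word}(a), we see that $a$ fails to survive with probability $O(m/R)$. Hence, under this conditioning,
\begin{equation}\label{eq:U}
\Prob(a\notin U)\ll m/(R\eta).
\end{equation}
The right side is $o(\eta)$, so $|U|\ge(1-\eta)n$ with probability $1-o(1)$.

\smallskip\emph{Step 2: the sets $D_i$.}
Split $F$ into two nearly equal parts $F',F''$, and put $\mu=|F'||F''|/n\ge n^{2\eps}/5$. Let $Y$ count the pairs $(a,b)\in F'\times F''$ with $a\xrightarrow{h_{2i+1}}b$. Since $z$ fixes $F$, Lemma~\ref{lem:word}(a),(c) give
\[\E Y=(1+O(m/R))\mu,\qquad\E Y(Y-1)\le(1+O(m/R))\mu^2.\]
Condition on the trajectory of one such pair. Its midpoint $a^{h_{2i}}$ is the result of a step of $h^{-1}$. In the proof of Lemma~\ref{lem:word}(a) we may also require this answer to be mobile, at a cost absorbed in the error term. Comparison with (c) shows that the pairs whose midpoint is not mobile number $O(\mu m/R)$ in expectation. By \eqref{eq:U}, those whose midpoint is outside $U$ number $O(\mu m/(R\eta))$ in expectation.

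By Chebyshev's and Markov's inequalities, with probability $1-o(1)$ all the sets
\[D_i=\{a\in F_{2i+1}:a^{h_{2i}}\in U\}\qquad(1\le i\le L)\]
have at least $\mu/2$ points. Put $g_i=h_{2i}$. Then (i) and (ii) hold. Both $K$ and $w$ fix every $D_i$ pointwise.

\smallskip\emph{Step 3: moments of the transition probabilities.}
Let $x,y\in\Omega_2$. A random \emph{route} from $x$ to $y$ is a sequence of pairs $\alpha_1,\beta_1,\dots,\alpha_q,\beta_q$, built from $q+1$ independent \emph{junctions}. The end junctions are $\alpha_1=x^{k_0}$ and $\beta_q=y^{k_q^{-1}}$. For $0<i<q$, the $i$th inner junction consists of a uniform $\beta_i\in\Omega_2$ and $\alpha_{i+1}=\beta_i^{k_i}$.

A route has two \emph{strands}, given by the two coordinates. Each strand has $q$ \emph{links}, the $i$th going from a coordinate of $\alpha_i$ to the same coordinate of $\beta_i$. The route is \emph{simple} if its $4q$ entries are distinct and mobile. It is \emph{realised} if $a\xrightarrow{w}b$ for every link $(a,b)$. Given $h$, put
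\[N(x,y)=|\Omega_2|^q\,\Prob(\text{the route is simple and realised}).\]
Then $N(x,y)/|\Omega_2|$ is the probability that $x^Z=y$ and that the route actually taken is simple and regular. We claim that, for each fixed $t$,
\begin{equation}\label{eq:moments}
\max_{x,y}\E_hN(x,y)^t\ll_tm^{4qt},\qquad
\E_{h,x,y}(N(x,y)-1)^2\ll m^{8q+2}/R.
\end{equation}

Colour $[n]$ at random with $4q$ colours, one for each position in a route. Call a route \emph{well coloured} if every entry has the colour of its position. A simple route is well coloured with probability $\kappa=(4q)^{-4q}$. By Jensen's inequality, we may bound the moments of $N$ from above by counting only well coloured routes, each with weight $\kappa^{-1}$.

Consider $t$ simple, well coloured, realised routes. Entries can coincide only if they occupy the same position. As $w$ is a permutation, two links are then either equal or disjoint. If $J$ links repeat links of earlier routes, Lemma~\ref{lem:word}(b) bounds the probability of realisation by $O_t(m^{4qt}n^{J-2qt})$.

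Now fix the earlier routes. Prescribe which links of the next route repeat which earlier links, $J'\ge1$ of them in all. We show that
\begin{equation}\label{eq:overlap}
\Prob(\text{the prescribed repetitions occur})\ll n^{-J'}/R.
\end{equation}
An end junction with a prescribed entry contributes a factor at most $1/R$. An inner junction contributes $O(1/n)$ for each strand on which it has a prescribed entry. It contributes a further $1/R$ if both of its entries on some strand are prescribed. A strand with $l$ prescribed links, where $0<l<q$, has prescribed entries at $l$ or more inner junctions, and at $l+1$ or more if it has none at an end junction. This proves \eqref{eq:overlap} unless some strand is prescribed entirely. In that case every junction contributes $1/R$, and the probability is $O(n^{2-J'}R^{-q-1})$. As $R^q\ge n^2$, \eqref{eq:overlap} holds here too.

There are $O_t(1)$ ways to prescribe repetitions, so the first bound in \eqref{eq:moments} follows. For the second, take $t=2$ and let $x,y$ be uniform. Pairs of routes with a repetition contribute $O(m^{8q}/R)$ to $\E N^2$. The probability that two routes are simple and that $z$ takes one of their entries to another is $O(1/R)$, so such pairs contribute $O(m^{8q}/R)$ as well. Each remaining pair is well coloured with probability $\kappa^2$, and Lemma~\ref{lem:word}(c) applies to it. Thus $\E N^2\le1+O(m^{8q+2}/R)$. Finally, a route is simple with probability $1-O(1/R)$, so $\E N\ge1-O(m/R)$ by Lemma~\ref{lem:word}(a). This proves \eqref{eq:moments}.

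Take $t=\lceil300/\eps\rceil$ and $c$ small. By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{eq:N}
\max_{x,y}N(x,y)\le n^{\eps/30},\qquad\E_{x,y}|N(x,y)-1|\le n^{-\eps/7}.
\end{equation}

\smallskip\emph{Step 4: every pair in $U$ mixes.}
Let $O\subseteq\Omega_2$ be a $K$-orbit of pairs of mobile points, so that $|O|\ge R$. Let $Y_O$ count the pairs $(a,b)\in O$ with $a\xrightarrow{w}b$. Each such pair meets at most two others. Applying Lemma~\ref{lem:word}(b) to four disjoint pairs gives
\[\Prob(Y_O\ge|O|R^{-1/2})\ll(m^2R^{1/2}/n)^4=o(n^{-2}).\]
So we may fix $h$ with $Y_O<|O|R^{-1/2}$ for every $O$, and with all the properties found above.

Let $x$ be a pair of distinct points of $U$. Both survive $Z$ with probability at least $1-2\eta$. While they survive, an entry of $\alpha_i$ or $\beta_i$ equals an entry with a smaller index with probability $O(1/R)$. An entry of $\beta_i$ equals the entry of $\alpha_i$ on the other strand, along a regular trajectory, with probability $O(R^{-1/2})$. Hence the measure $N(x,\cdot)/|\Omega_2|$ has mass $1-O(\eta)$. Let $Z'$ be an independent copy of $Z$. By \eqref{eq:N}, the distance of $x^{ZZ'}$ from uniform is
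\[O(\eta)+O(n^{\eps/30-\eps/7})=O(\eta).\]
Define $\sigma$ by replacing each $k_i$ in $ZZ'$ with an independent short random element of $K$ from Lemma~\ref{lem:walk}, with $r=2$. Then (iii) and (iv) hold, and all lengths are $O(4^LT)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
\subsection{Moving many points}
Keep the notation of Prop.~\ref{prop:nest}. Put $T'=2C4^LT$ and $M=\lfloor n^{\eps/20}\rfloor$. The sets $E$ and $\Lambda$ below allow us to keep other points inside $U$ during the recursion.

\begin{lem}\label{lem:hanoi}
Let $0\le i\le L$, $s\ge0$ and $1\le k\le\binom{s+L-i}{s}$. Let $x,x'$ be $k$-tuples of distinct points of $U$. Let $E\subseteq U$ avoid $x$, with $k+|E|\le M$, and let $\Lambda\subseteq[n]$ have at most $\eta n$ points. Then some element of length at most $5^{s+L-i}T'$ fixes $D_1,\dots,D_i$ pointwise, takes $x$ to $x'$, and takes $E$ outside $\Lambda$.
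\end{lem}
\begin{proof}
First let $k=1$. Let $v$ be a uniform point. By (iv), we can choose copies $\sigma,\sigma'$ of the random element, independent given $v$, such that $x^\sigma=v=x'^{\sigma'}$ with probability $1-O(\eta)$. For $b\in E$, the pair $(v,b^\sigma)$ is $O(\eta)$-close to uniform. Hence $b^\sigma\in\Lambda^{\sigma'}$ with probability $O(\eta)$. Since $M\eta=o(1)$, some value of $\sigma\sigma'^{-1}$ has the required properties.

Now let $k\ge2$, so that $s\ge1$ and $i<L$. We use induction on $s+L-i$. By Pascal's rule, we can write $x=(x_1,x_2)$ and $x'=(x_1',x_2')$ with non-empty parts, so that the lemma applies to the first parts with parameters $(i,s-1)$ and to the second parts with $(i+1,s)$.

Put $g=g_{i+1}$, and choose a tuple $y$ of distinct points of $D_{i+1}$ of the same length as $x_1$. By induction, some $f$ fixing $D_1,\dots,D_i$ pointwise takes $x_1$ to $y^g$ and takes $x_2\cup E$ into $U^g$. So $fg^{-1}$ takes $x_1$ to $y$, and takes $x_2\cup E$ into $U$. In the same way, some $f'g^{-1}$ takes $x_1'$ to $y$ and $x_2'$ into $U$.

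By induction again, some $f''$ fixing $D_1,\dots,D_{i+1}$ pointwise takes $x_2^{fg^{-1}}$ to $(x_2')^{f'g^{-1}}$, and takes $E^{fg^{-1}}$ outside $\Lambda^{f'g^{-1}}$. It fixes $y$. Hence
\[fg^{-1}\cdot f''\cdot gf'^{-1}\]
is the element we want. Its length is at most $(3\cdot5^{s+L-i-1}+2)T'\le5^{s+L-i}T'$.
\end{proof}

Take $i=0$, fix $x$ and vary $x'$. Under the hypotheses of Prop.~\ref{prop:nest}, we obtain, for every $s\ge0$,
\begin{equation}\label{eq:growth}
\log\bigl|A^{2C\cdot20^L5^sT}\bigr|\ge\min\left(\binom{s+L}{L},\,M\right).
\end{equation}

\subsection{The iteration}
\begin{proof}[Proof of the Main Theorem]
Every ball below has radius $\ell n^{O(1)}$. By \eqref{eq:sep}, we may assume that they are all separated.

Lemma~\ref{lem:walk} lets us apply \eqref{eq:growth} with $L=8$ and $s=\lfloor\log n\rfloor$. This gives a ball $B$ with $\log|B|\gg(\log n)^8$. By Prop.~\ref{prop:seed}, some $A^{T_1}$ with $\ell n^C\le T_1\le\ell n^{O(1)}$ supports an $r_1$-uniform permutation, where $r_1=\lceil200\log n\rceil$.

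Let $c_0>0$ be small in terms of $\eps$. Suppose that $A^{T_i}$ supports an $r_i$-uniform permutation, with $T_i\ge T_1$ and $r_1\le r_i\le n^{c_0}$. Let $L$ be the largest integer with $C4^L\le r_i$. As $n$ is large, $r_i\le5^L$. With $s=125L$, we have $\binom{s+L}{L}\ge126^L\ge r_i^3$. So \eqref{eq:growth} gives a ball $B_i$ of radius $r_i^{O(1)}T_i$ with
\[\log|B_i|\ge r_i^3\ge3r_i^2\log n.\]
By Prop.~\ref{prop:cheap}, we may continue with
\[r_{i+1}=r_i^2,\qquad T_{i+1}=r_i^{O(1)}T_i.\]
Stop at the last $i$ with $r_i\le n^{c_0}$. Since $r_1\cdots r_i\le r_i^2$, the ball $B_i$ has radius $\ell n^{O(1)}$. Also $\log|B_i|\ge r_i^2>n^{c_0}$. Now Thm.~\ref{thm:large} completes the proof.
\end{proof}

\subsection{The corollaries}
\begin{proof}[Proof of Cor.~\ref{cor:element}]
Write $\rho(y)n$ for the number of cycles of a permutation $y$, and $\delta(y)n$ for its number of fixed points. Let $y_0$ be the given element, and put $c=\eps/100$. If $\rho(y_0)\le n^{-c}$, apply the Main Theorem to $\langle y_0\rangle$. Assume otherwise.

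Given $y_i$, put $\rho_i=\rho(y_i)$. At least half of the cycles of $y_i$ have length at most $2/\rho_i$. So some power $y_{i+1}=y_i^j$ with $1\le j\le2/\rho_i$ has $\delta(y_{i+1})\ge\rho_i^2/4$. Stop at the first $i$ for which $\rho_i\ge1/2$ or $\rho_{i+1}\le\rho_i^{1/2}$, and put $y=y_{i+1}$. This is a power of $y_0$ with exponent at most $4\rho_0^{-4}<n^\eps$, so $y\ne e$.

Write $\rho=\rho(y)\ge n^{-c}$ and $\delta=\delta(y)$. By Thm.~\ref{thm:bam} we may assume that $\delta<0.4$, whence $\rho\le0.7$. If $\rho_i\ge1/2$, then $\delta\ge1/16\ge\rho^8$. Otherwise $\delta\ge\rho_i^4\ge\rho^8$.

Let $k=O(\log n)$ be least with $\rho^k\le n^{-c}$. Then $\delta^k\ge n^{-16c}$. Let $K$ be generated by $k$ conjugates of $y$ by independent $2$-uniform permutations of polynomial length. By Chebyshev's inequality, $K$ has at least $n^{0.9}$ fixed points with probability $1-o(1)$.

To count orbits, move a point $a$ by a uniformly random power of each conjugate in turn. Do this twice, with independent powers. At each step, equal positions remain equal with probability $(1+O(n^{-10}))\rho$, and distinct positions become equal with probability $O(1/n)$. The final positions therefore agree with probability $O(n^{-c})$. This probability is at least $\E(1/|a^K|)$. Summing over $a$, we find that $K$ has $O(n^{1-c})$ orbits in expectation. So some choice of $K$ satisfies the hypothesis of the Main Theorem, with $c/2$ in place of $\eps$.
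\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:cycles}]
If the cycles of length $j$ cover at least $n^{1/2+\eps}$ points, apply Cor.~\ref{cor:element} to $g^j\in A^{\ell n}$. The last assertion follows by summing over $j\le n^{1/2-2\eps}$.
\end{proof}

\end{document}
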